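\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\rmax}{r_{\max}}
\newcommand{\rgen}{r_{\mathrm{gen}}}
\DeclareMathOperator{\rk}{rk}

\title{Maximal rank for sufficiently ample embeddings\\ of projective varieties and scrolls}
\author{Claude}
\date{Autonomous unpublished manuscript}

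\begin{document}
\maketitle

\begin{abstract}
The rank of a point with respect to an embedded projective variety $X$ is the least number of points of $X$ needed to span it. We determine the leading term of the maximal rank for every projective variety and all its sufficiently ample embeddings, in any characteristic. The ratio of the maximal rank to the generic rank tends to $2$ for curves, to $3/2$ for surfaces, and to $1$ in every dimension $n\geqslant 3$. The general bound of Blekherman and Teitler for this ratio is $2$. More generally, we treat the scroll of any vector bundle of rank $e$ on $X$, which includes the problem of decomposing $e$ forms simultaneously. The limit is then $(n+e)/(n+e-1)$ for $n\leqslant 2$, and $1$ for $n\geqslant 3$. The upper bound comes from linear relations among points of $X$ which can be deformed in every direction. The lower bound comes from apolarity along a double divisor. The formula for the maximal rank also holds over the real and $p$-adic numbers.
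\end{abstract}

{\footnotesize\noindent\textbf{keywords}: maximal rank, simultaneous Waring problem, sufficiently ample line bundles, apolarity, toric degenerations}

\tableofcontents

\section{Introduction}

The base field $\kk$ is algebraically closed, of arbitrary characteristic. Other fields are treated in Appendix~\ref{app}. Varieties are reduced and irreducible, and may be singular.

\subsection{Generic and maximal rank}

Let $X$ be a projective variety of dimension $n\geqslant 1$, embedded by a complete linear system $|L|$. The \emph{rank} of a point of the ambient projective space is the least $r$ such that it lies in the span of $r$ points of $X$. For Veronese varieties in characteristic zero this is the Waring rank of a form, and for Segre varieties it is tensor rank. The rank of a general point is governed by the dimensions of the secant varieties. The largest rank is harder to find, because rank is not semicontinuous and may jump up at special points.

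We work with the following more general definition, which our induction needs even in the case of line bundles.

\begin{defin}\label{def_rank}
Let $\cE$ be a vector bundle on $X$. The \emph{rank} of a functional $F\in H^0(X,\cE)^*$ is the least $r$ for which there are points $p_1,\dots,p_r\in X$ and functionals $\varphi_i$ on the fibres $\cE|_{p_i}$ with
\[
F(f)=\varphi_1(f(p_1))+\dots+\varphi_r(f(p_r))\qquad\text{for all } f\in H^0(X,\cE).
\]
The largest rank is denoted $\rmax(\cE)$, and the rank of a general $F$ is denoted $\rgen(\cE)$.
\end{defin}

For $\cE=L$ we recover the previous notion. For $\cE=L^{\oplus e}$ we count the points of $X$ needed to span $e$ given points simultaneously. For a very ample bundle $\cE$ we get the rank with respect to the scroll $\PP(\cE)$. If $\cE$ has rank $e$, then each pair $(p_i,\varphi_i)$ depends on $n+e$ parameters, so
\begin{equation}\label{eq_count}
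\frac{h^0(\cE)}{n+e}\leqslant \rgen(\cE)\leqslant \rmax(\cE)\leqslant h^0(\cE).
\end{equation}
The problem we solve is to locate $\rmax(\cE)$ in this range, to leading order, as $\cE$ is twisted by more and more positive line bundles.

\subsection{Maximal rank of a sufficiently ample embedding}

We write line bundles additively and put $E(L)=E\otimes L$. The following terminology goes back to Green \cite{Gre84}.

\begin{defin}
A statement holds for \emph{sufficiently ample} $L$ if there is a line bundle $L_0$ such that it holds whenever $L-L_0$ is ample.
\end{defin}

This is stronger than a statement about high multiples of one ample bundle. On a product of projective spaces, for instance, it allows all multidegrees with large entries, however unbalanced. For positive integers $n$ and $e$ set
\[
c(n,e)=\begin{cases}
\dfrac{1}{n+e-1}&\text{if } n\leqslant 2,\\[3mm]
\dfrac{1}{n+e}&\text{if } n\geqslant 3.
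\end{cases}
\]

\begin{thm}\label{thm_main}
Let $X$ be a projective variety of dimension $n\geqslant1$, let $E$ be a vector bundle of rank $e\geqslant 1$ on $X$, and let $\varepsilon>0$. Then for sufficiently ample $L$
\[
\left|\frac{\rmax(E(L))}{h^0(E(L))}-c(n,e)\right|\leqslant\varepsilon .
\]
The upper bound remains true if the points $p_i$ are required to lie in any prescribed non-empty open subset of $X$.
\end{thm}

Thus on curves and surfaces the worst functionals lose one parameter per point. From dimension three onwards the parameter count \eqref{eq_count} is asymptotically correct even for the worst functional. The answer does not depend on the geometry or the singularities of $X$, on the Chern classes of $E$, or on the characteristic.

\begin{cor}\label{cor_ratio}
In the setting of Theorem~\ref{thm_main}, for sufficiently ample $L$ the ratio $\rmax(E(L))/\rgen(E(L))$ is within $\varepsilon$ of $(n+e)/(n+e-1)$ if $n\leqslant 2$, and within $\varepsilon$ of $1$ if $n\geqslant 3$.
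\end{cor}

Both halves of the theorem follow from explicit inequalities which hold without any positivity assumption on $L$, see Theorems~\ref{thm_upper} and~\ref{thm_lower}.

\subsection{Earlier bounds on the maximal rank}

For Veronese varieties, finding the maximal rank is the little Waring problem for forms, see \cite{Ger96}. The generic rank of forms is known by the theorem of Alexander and Hirschowitz \cite{AH95}, who also proved an interpolation theorem for high multiples of an ample bundle on any variety \cite{AH00}. Simultaneous decompositions were studied already by Terracini \cite{Ter15}.

For an arbitrary embedded complex variety, Landsberg and Teitler \cite{LT10} showed that $\rmax(L)\leqslant h^0(L)-n$. Better bounds for forms were given in \cite{BBS08}, \cite{Jel14} and \cite{BDP17}, but for fixed $n$ and growing degree they are still asymptotic to $h^0(L)$. Blekherman and Teitler \cite{BT15} proved the general inequality
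\begin{equation}\label{eq_BT}
\rmax\leqslant 2\,\rgen ,
\end{equation}
and small additive improvements appear there and in \cite{BHMT18}. By Corollary~\ref{cor_ratio}, the factor $2$ is asymptotically optimal only for line bundles on curves. In dimension $n\geqslant 3$ we know of no published bound for sufficiently ample embeddings with a smaller factor.

Two special cases of Theorem~\ref{thm_main} are well known. Binary forms of degree $d$ have maximal rank $d$. Ternary forms have maximal rank $d^2/4+O(d)$: the lower bound is attained by monomials, by Carlini, Catalisano and Geramita \cite{CCG12}, and the upper bound is due to De Paris \cite{DP16}. Our theorem shows that every surface behaves like the plane. Forms of higher than generic rank in four variables were found by Buczy\'nski and Teitler \cite{BuT16}.

For $X=\PP^n$ and a trivial bundle $E$, the theorem gives the leading term in the simultaneous little Waring problem.

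\begin{cor}\label{cor_forms}
Assume that $\kk$ has characteristic zero, and fix $n$ and $e$. Let $r(d)$ be the least integer such that any $e$ forms of degree $d$ in $n+1$ variables lie in the span of $r(d)$ powers of linear forms. Then
\[
\lim_{d\to\infty}\ \frac{r(d)}{\binom{n+d}{n}}=
\begin{cases}
1&\text{if } n=1,\\
e/(e+1)&\text{if } n=2,\\
e/(e+n)&\text{if } n\geqslant 3.
\end{cases}
\]
\end{cor}

For example, the worst pair of ternary forms needs about $d^2/3$ powers, while a general pair needs about $d^2/4$. The theorem applies in the same way to partially symmetric tensors of a fixed format, as the smallest of the degrees tends to infinity.

\subsection{Overview}

Section~\ref{sec_ample} estimates the number of sections uniformly over sufficiently ample line bundles. In Section~\ref{sec_relations} we reduce the upper bound to the construction of a single linear relation among points, at which the addition map is smooth. We show that it is enough to find such relations for spaces spanned by monomials, and that they can be glued. Section~\ref{sec_boxes} constructs short relations for boxes of monomials. The central construction is in dimension three. The main theorem is proved in Section~\ref{sec_proof}, by tiling for the upper bound and by apolarity for the lower bound. Section~\ref{sec_questions} lists what remains open. Appendix~\ref{app} extends the theorem to fields such as $\mathbb{R}$ and $\QQ_p$.

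\section{Sufficiently ample line bundles}\label{sec_ample}

\subsection{Nef classes, vanishing and Riemann--Roch}

Fix a very ample line bundle $H$ on the $n$-dimensional projective variety $X$. We write $\equiv$ for numerical equivalence and $N^1(X)$ for the group of numerical classes of line bundles. By \cite{Kle66}, this group is finitely generated, the sum of a nef class and an ample class is ample, and a product of nef classes has non-negative degree on every effective cycle.

In particular, a statement holds for sufficiently ample $L$ if and only if there is an integer $\lambda$ such that it holds whenever $L-\lambda H$ is nef. Finitely many such statements hold simultaneously. We use two further standard results.

\begin{thm}[Fujita vanishing, {\cite[Thm~(1)]{Fuj83}}]\label{thm_fujita}
For every coherent sheaf $\cF$ on $X$ there is an integer $\lambda$ such that $H^i(X,\cF(M))=0$ for all $i>0$ and all line bundles $M$ with $M-\lambda H$ nef.
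\end{thm}

\begin{thm}[Riemann--Roch, {\cite[\S18.3]{Ful98}}]\label{thm_RR}
For every vector bundle $\cF$ on $X$ there are $k$-cycles $\tau_k$ with rational coefficients, for $0\leqslant k\leqslant n$, such that $\tau_n=(\rk\cF)[X]$ and
\[
\chi(\cF(M))=\sum_{k=0}^n \frac{M^k\cdot\tau_k}{k!}\qquad\text{for every line bundle } M.
\]
\end{thm}

\subsection{Counting sections uniformly}

\begin{lemma}\label{lem_sections}
Fix a vector bundle $\cF$ on $X$, a rational number $\theta>0$, a class $R\in N^1(X)\otimes\QQ$, and $\varepsilon>0$. If $L$ is sufficiently ample, then every line bundle $M\equiv\theta L+R$ satisfies $H^i(X,\cF(M))=0$ for $i>0$, and
\[
\left|h^0(\cF(M))-(\rk\cF)\,\theta^n\frac{L^n}{n!}\right|\leqslant\varepsilon L^n .
\]
\end{lemma}

\begin{proof}
Suppose that $L-\lambda H$ is nef. Then $M-(\theta\lambda H+R)$ is nef, so for large $\lambda$ the vanishing follows from Theorem~\ref{thm_fujita}. Substituting $M\equiv\theta L+R$ in Theorem~\ref{thm_RR} gives
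\[
h^0(\cF(M))=(\rk\cF)\,\theta^n\frac{L^n}{n!}+\sum_{k<n}L^k\cdot\eta_k ,
\]
where the rational $k$-cycles $\eta_k$ do not depend on $L$. It is therefore enough to bound $L^k\cdot Y$ for a fixed subvariety $Y$ of dimension $k<n$.

Choose a chain $X=Y_n\supset\dots\supset Y_k=Y$, where $Y_{i-1}$ is a component of the intersection of $Y_i$ with a hypersurface containing $Y$ but not $Y_i$. Let $a$ be the product of the degrees of these hypersurfaces, in the embedding given by $H$. Then $aH^{n-k}-[Y]$ is the class of an effective cycle. Since $L$, $H$ and $L-\lambda H$ are nef,
\[
0\leqslant L^k\cdot Y\leqslant a\,L^k\cdot H^{n-k}\leqslant a\lambda^{k-n}L^n .
\]
The claim follows by taking $\lambda$ large.
\end{proof}

\section{Regular relations}\label{sec_relations}

\subsection{One relation bounds all ranks}

Let $U$ be a smooth affine variety and let $V\subset\cO(U)^{e}$ be a finite dimensional subspace. Put $Y=U\times(\Aff^e\setminus\{0\})$. For $f=(f_1,\dots,f_e)\in V$ and $y=(p,v)\in Y$ write $\langle y,f\rangle=\sum_j v_jf_j(p)$. We call $v$ the \emph{weight} of $y$. Consider the addition map
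\[
\Phi_r\colon Y^r\to V^*,\qquad \Phi_r(y_1,\dots,y_r)(f)=\sum_{i=1}^r\langle y_i,f\rangle .
\]

\begin{defin}
A tuple $(y_1,\dots,y_r)\in Y^r$ is \emph{regular} if the differential of $\Phi_r$ at this tuple is surjective. It is a \emph{relation} if $\Phi_r$ maps it to $0$. We denote by $\rho(V)$ the least length $r$ of a regular relation, with $\rho(0)=0$.
\end{defin}

Explicitly, a tuple is regular if and only if $f=0$ is the only element of $V$ satisfying
\begin{equation}\label{eq_regular}
f_1(p)=\dots=f_e(p)=0\quad\text{and}\quad\sum_j v_j\,df_j(p)=0
\end{equation}
for all its members $(p,v)$.

We shall build relations first over the field $\kk((t))$ and then return to $\kk$. The first step uses the formal implicit function theorem.

\begin{lemma}\label{lem_ift}
Suppose that $g_1,\dots,g_N\in\kk[[z_1,\dots,z_M,t]]$ vanish at the origin and that the matrix $(\partial g_i/\partial z_j)$ has rank $N$ there. Then there is $z(t)\in (t\,\kk[[t]])^M$ such that $g_i(z(t),t)=0$ for all $i$. The matrix still has rank $N$ at $(z(t),t)$. \qed
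\end{lemma}

The second step uses a consequence of the Nullstellensatz:
\begin{equation}\label{eq_special}
\text{a $\kk$-scheme of finite type with a $\kk((t))$-point has a $\kk$-point.}
\end{equation}
This applies to the regular relations of a given length, as they form a locally closed subscheme of $Y^r$.

\begin{lemma}\label{lem_basic}
\begin{enumerate}
\item[\textup{(i)}] The map $\Phi_{\rho(V)}$ is surjective.
\item[\textup{(ii)}] $\rho(V)\leqslant 2\dim V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (ii), choose points $(p_i,v^{(i)})\in Y$ which give a basis of $V^*$. Together with the points $(p_i,-v^{(i)})$ they form a relation, which is regular by \eqref{eq_regular}.

For (i), let $r=\rho(V)$ and $F\in V^*$. Apply Lemma~\ref{lem_ift} to the components of $\Phi_r-tF$, written in local parameters at a regular relation. We get a $\kk[[t]]$-point of $Y^r$ mapping to $tF$. Dividing all its weights by $t$ gives a $\kk((t))$-point of $\Phi_r^{-1}(F)$, and \eqref{eq_special} applies.
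\end{proof}

Doubling an arbitrary regular tuple, as in the proof of (ii), is essentially the argument of Blekherman and Teitler for \eqref{eq_BT}. We need regular relations which are half as long.

\subsection{Monomial spaces and cuts}

Write $[e]=\{1,\dots,e\}$ and let $\epsilon_1,\dots,\epsilon_e$ be the standard basis of $\kk^e$. To $\gamma=(a,j)\in\ZZ^n\times[e]$ we attach the monomial $x^\gamma=x^a\epsilon_j$ on the torus $U=(\Aff^1\setminus\{0\})^n$. For a finite set $\Gamma\subset\ZZ^n\times[e]$, let $\rho(\Gamma)$ be the value of $\rho$ on the span of these monomials. The part of $\Gamma$ in $\ZZ^n\times\{j\}$ is its $j$-th \emph{layer}.

The number $\rho(\Gamma)$ does not change when the layers are permuted. It also does not change when a single layer is translated, since this is undone by multiplying the corresponding coordinate of the weight by a monomial.

The next two lemmas adapt familiar degenerations to relations. Cutting sets of monomials was used for interpolation at general points by Dumnicki \cite{Dum07} and Draisma \cite{Dra08}. Passing to lowest monomials is the first step in the construction of Newton--Okounkov bodies, see \cite{LM09}.

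\begin{lemma}\label{lem_cut}
Let $w\in\ZZ^n$ and $b_1,\dots,b_e\in\ZZ$. Let $\Gamma_+$ be the set of $(a,j)\in\Gamma$ with $w\cdot a+b_j>0$, and let $\Gamma_-=\Gamma\setminus\Gamma_+$. Then $\rho(\Gamma)\leqslant\rho(\Gamma_+)+\rho(\Gamma_-)$.
\end{lemma}

\begin{proof}
Put $\ell(a,j)=w\cdot a+b_j$. Replacing $\ell$ by $2\ell-1$, we may assume that $\ell<0$ on $\Gamma_-$. Let a scalar $t\neq0$ act on $Y$ by multiplying the $i$-th coordinate of $p$ by $t^{w_i}$ and the $j$-th coordinate of $v$ by $t^{b_j}$. Then $\langle t\cdot y,x^\gamma\rangle=t^{\ell(\gamma)}\langle y,x^\gamma\rangle$.

Consider $\rho(\Gamma_+)$ unknown points $y_i\in Y$ and $\rho(\Gamma_-)$ unknown points $y'_i\in Y$. The tuple formed by all $y_i$ and all $t\cdot y'_i$ is a relation for $\Gamma$ exactly when
\begin{align*}
\sum_i\langle y_i,x^\gamma\rangle+t^{\ell(\gamma)}\sum_i\langle y'_i,x^\gamma\rangle&=0\qquad\text{for }\gamma\in\Gamma_+,\\
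t^{-\ell(\gamma)}\sum_i\langle y_i,x^\gamma\rangle+\sum_i\langle y'_i,x^\gamma\rangle&=0\qquad\text{for }\gamma\in\Gamma_- .
\end{align*}
It is regular exactly when the Jacobian matrix of these equations in the unknowns $y_i,y_i'$ has rank $|\Gamma|$.

All exponents of $t$ are positive, so at $t=0$ the system separates into the equations of a relation for $\Gamma_+$ and those of a relation for $\Gamma_-$. A pair of regular relations solves it, with Jacobian of rank $|\Gamma|$. Lemma~\ref{lem_ift} gives a regular relation for $\Gamma$ over $\kk((t))$, and \eqref{eq_special} gives one over $\kk$.
\end{proof}

\subsection{Degeneration to monomials}

Return to an arbitrary $V\subset\cO(U)^e$. Fix a point $p\in U$ and functions $x_1,\dots,x_n\in\cO(U)$ which are local parameters at $p$. Taylor expansion embeds $V$ in $\kk[[x_1,\dots,x_n]]^e$. Order $\NN^n\times[e]$ lexicographically. Every non-zero $f\in V$ has a lowest monomial, and we let $\Gamma(V)$ be the set of their exponents. By Gaussian elimination, $|\Gamma(V)|=\dim V$.

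\begin{lemma}\label{lem_degeneration}
$\rho(V)\leqslant\rho(\Gamma(V))$.
\end{lemma}

\begin{proof}
Choose a basis $(f_\gamma)_{\gamma\in\Gamma(V)}$ of $V$ such that the lowest term of $f_\gamma$ is $x^\gamma$. Let $B$ be an integer larger than $e$ and than all coordinates of the elements of $\Gamma(V)$. Put $w_i=B^{n+1-i}$ and $\ell(a,j)=w\cdot a+j$. Comparing expansions in base $B$, we see that $\ell(\gamma')>\ell(\gamma)$ whenever $\gamma\in\Gamma(V)$ and $\gamma'>\gamma$. Hence
\[
g_\gamma(z,v,t):=t^{-\ell(\gamma)}\sum_{j=1}^e t^{j}v_j\,f_{\gamma,j}(t^{w_1}z_1,\dots,t^{w_n}z_n)
\]
belongs to $\kk[z,v][[t]]$, and $g_\gamma(z,v,0)=\langle(z,v),x^\gamma\rangle$.

Let $r=\rho(\Gamma(V))$ and consider the equations $\sum_{i=1}^r g_\gamma(z^{(i)},v^{(i)},t)=0$ for $\gamma\in\Gamma(V)$. A regular relation for $\Gamma(V)$ solves them at $t=0$. By Lemma~\ref{lem_ift} it lifts to a solution over $\kk[[t]]$ with Jacobian of rank $\dim V$.

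For each $i$, the substitution $x_k=t^{w_k}z^{(i)}_k(t)$ defines a $\kk[[t]]$-point of $U$ centred at $p$. Give it the weight $(t^jv^{(i)}_j(t))_j$. These $r$ points form a relation for $V$ over $\kk((t))$. The matrix of the differential of $\Phi_r$, in the coordinates $x$ and $v$, differs from the above Jacobian only by multiplication of rows and columns by powers of $t$. So the relation is regular, and \eqref{eq_special} completes the proof.
\end{proof}

\section{Boxes of monomials}\label{sec_boxes}

Let $I_q=\{0,\dots,q-1\}$. A \emph{box} with sides $q_1,\dots,q_n$ is the set $I_{q_1}\times\dots\times I_{q_n}$. We repeatedly use a consequence of Lagrange interpolation. If $P$ is monic of degree $q$ with simple roots and $\deg g<q$, then
\begin{equation}\label{eq_lagrange}
\sum_{P(x)=0}\frac{g(x)}{P'(x)}=\text{the coefficient of $x^{q-1}$ in $g$}.
\end{equation}

\subsection{Trading a variable for a layer}

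\begin{lemma}\label{lem_staircase}
Let $Q\subset\ZZ^{n-1}$ be finite, let $q,q'\geqslant1$, and put
\[
S=\bigl(Q\times I_q\times\{1\}\bigr)\cup\bigl(Q\times I_{q'}\times\{2,\dots,e\}\bigr)\subset\ZZ^n\times[e].
\]
Then $\rho\bigl(Q\times I_{q+(e-1)q'}\times[e]\bigr)\leqslant e\,\rho(S)$.
\end{lemma}

\begin{proof}
In layer $j$, divide $I_{q+(e-1)q'}$ into $e$ consecutive intervals, the $j$-th of length $q$ and the others of length $q'$. Let $S_i$ be the union, over all layers, of the product of $Q$ with the $i$-th interval. The set $S_{i+1}\cup\dots\cup S_e$ is cut off by an inequality $a_n+b_j>0$ with suitable integers $b_j$. So Lemma~\ref{lem_cut}, applied repeatedly, bounds the left hand side by $\sum_i\rho(S_i)$. Each $S_i$ is obtained from $S$ by permuting and translating layers.
\end{proof}

\begin{lemma}\label{lem_trade}
For every finite $Q\subset\ZZ^{n-1}$ we have $\rho(Q\times I_{e+1}\times[e])\leqslant e\,\rho(Q\times[e+1])$.
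\end{lemma}

\begin{proof}
Take $q=2$ and $q'=1$ in Lemma~\ref{lem_staircase}. It suffices to show that $\rho(S)\leqslant\rho(Q\times[e+1])$. The monomials of $S$ define on $Y$ the functions $u_jx^a$ with $a\in Q$ and $j\in[e+1]$, where
\[
(u_1,\dots,u_{e+1})=(v_1,\dots,v_e,\,v_1x_n).
\]
This substitution identifies the open set $\{v_1\neq0\}\subset Y$ with the open set $\{u_1u_{e+1}\neq 0\}$ in the analogous variety for $Q\times[e+1]$, and it matches the two addition maps.

The group $\mathrm{GL}_{e+1}$ acts on the weights $u$ and preserves regular relations for $Q\times[e+1]$, because all layers of this set are equal. The weights are non-zero vectors, so a general group element moves any given regular relation into $\{u_1u_{e+1}\neq0\}$.
\end{proof}

The set on the left in Lemma~\ref{lem_trade} has $e$ times as many elements as the set on the right. So the number of points per monomial does not increase when we pass from $(n-1,e+1)$ to $(n,e)$.

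\subsection{A relation in dimension three}

Our relation is supported on square grids in parallel planes. Its regularity reduces to the following statement.

\begin{lemma}\label{lem_cauchy}
Let $(\alpha_i,\beta_i,\tau_i)$, for $i=1,\dots,4m$, be general points of $\Aff^3$. Let $g(x,y,z)$ be a polynomial of degree at most $1$ in each of $x$ and $y$.
\begin{enumerate}
\item[\textup{(i)}] If $\deg_z g<m$ and $g$ vanishes at all the points, then $g=0$.
\item[\textup{(ii)}] If $\deg_z g<4m$ and both $g$ and $dg$ vanish at all the points, then $g=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the polynomials form a space of dimension $4m$, and $4m$ general points impose independent conditions on it.

For (ii), let $P(z)=\prod_i(z-\tau_i)$. The polynomial $g(x,y,\tau_i)$ is a multiple of $(x-\alpha_i)(y-\beta_i)$, because it is singular at $(\alpha_i,\beta_i)$. By interpolation in $z$, there are scalars $\lambda_j$ with
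\[
g=\sum_j\lambda_j(x-\alpha_j)(y-\beta_j)\frac{P(z)}{z-\tau_j}.
\]
The vanishing of $\partial g/\partial z$ at the $i$-th point, divided by $P'(\tau_i)$, reads
\[
\sum_{j\neq i}\frac{(\alpha_i-\alpha_j)(\beta_i-\beta_j)}{\tau_i-\tau_j}\,\lambda_j=0 .
\]
It is enough to find one choice of parameters for which this linear system is non-singular. Take distinct $\tau_i$. Put $\alpha_i=\beta_i=0$ for $i\leqslant 2m$ and $\alpha_i=\beta_i=1$ for $i>2m$. The two diagonal blocks of size $2m$ vanish. The two remaining blocks are Cauchy matrices $(1/(\tau_i-\tau_j))$, which are invertible.
\end{proof}

\begin{prop}\label{prop_three}
If the positive integer $m$ is invertible in $\kk$, then
\[
\rho\bigl(I_{2m-1}\times I_{2m-1}\times I_{(e+3)m-1}\times[e]\bigr)\leqslant 4e\,m^3 .
\]
\end{prop}

\begin{proof}
Use Lemma~\ref{lem_staircase} with $Q=I_{2m-1}\times I_{2m-1}$, $q=4m-1$ and $q'=m$. We need a regular relation of length $4m^3$ for $S$. The monomials of $S$ span the tuples $(f_1,\dots,f_e)$ of polynomials of degree at most $2m-2$ in each of $x$ and $y$, such that
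\[
\deg_zf_1\leqslant 4m-2\qquad\text{and}\qquad \deg_zf_j\leqslant m-1\ \text{ for } j\geqslant2 .
\]
Put $\pi(x)=x^m$. Choose general points $(\alpha_i,\beta_i,\tau_i)$ for $i=1,\dots,4m$, and let $P(z)=\prod_i(z-\tau_i)$. Our tuple consists of the $4m^3$ points $(x,y,\tau_i)$ with $\pi(x)=\alpha_i$ and $\pi(y)=\beta_i$. Such a point gets the weight
\[
v=\Bigl(\frac{1}{\pi'(x)\,\pi'(y)\,P'(\tau_i)},\,0,\dots,0\Bigr).
\]

\emph{The tuple is a relation.} A polynomial $g(x)$ of degree at most $2m-2$ can be written as $g_0+\pi g_1$, with $\deg g_0\leqslant m-1$ and $\deg g_1\leqslant m-2$. By \eqref{eq_lagrange}, the sum $\sum_{\pi(x)=\alpha}g(x)/\pi'(x)$ is the coefficient of $x^{m-1}$ in $g_0+\alpha g_1$. This does not depend on $\alpha$, and we call it $\sigma(g)$. Hence the value of our tuple on the monomial $x^ay^bz^h\epsilon_1$ is
\[
\sigma(x^a)\,\sigma(x^b)\sum_i\frac{\tau_i^h}{P'(\tau_i)} .
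\]
This is zero by \eqref{eq_lagrange}, since $h\leqslant 4m-2$. On the other layers the tuple vanishes because its weights do.

\emph{The tuple is regular.} Suppose that $f$ satisfies \eqref{eq_regular}. Then all $f_j$, and also $df_1$, vanish at all $4m^3$ points. These are separate conditions on the components $f_j$. They are invariant under multiplication of $x$ and $y$ by $m$-th roots of unity. So we may assume that each $f_j$ is an eigenvector of this action, that is,
\[
f_j=x^{a_j}y^{b_j}g_j(x^m,y^m,z),\qquad 0\leqslant a_j,b_j<m,
\]
where $g_j$ has degree at most $1$ in each of its first two variables. The map $(x,y,z)\mapsto(x^m,y^m,z)$ is \'etale on the torus. Thus all $g_j$, and also $dg_1$, vanish at the points $(\alpha_i,\beta_i,\tau_i)$. Lemma~\ref{lem_cauchy}(ii) gives $g_1=0$, and Lemma~\ref{lem_cauchy}(i) gives $g_j=0$ for $j\geqslant2$.
\end{proof}

\subsection{All dimensions}

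\begin{prop}\label{prop_boxes}
For all $n,e\geqslant1$ there is a positive integer $K=K(n,e)$ with the following property. For every $m\geqslant 1$ there is a box $Q\subset\ZZ^n$ whose sides add up to at most $Km$, and
\[
\rho(Q\times[e])\leqslant\Bigl(c(n,e)+\frac Km\Bigr)\,e\,|Q| .
\]
\end{prop}

\begin{proof}
For $n=1$ take $Q=I_m$. Let $P$ be monic of degree $m+1$ with simple non-zero roots, and give each root $x$ the weight $(1/P'(x),0,\dots,0)$. This is a relation by \eqref{eq_lagrange}. It is regular, because a non-zero polynomial of degree less than $m$ cannot have $m+1$ roots. So $\rho(Q\times[e])\leqslant m+1$, which suffices as $c(1,e)=1/e$.

For $n=3$ we may assume that $m$ is invertible in $\kk$, replacing it by $m+1$ if necessary. The box of Proposition~\ref{prop_three} satisfies
\[
\frac{\rho(Q\times[e])}{e\,|Q|}\leqslant\frac{4m^3}{(2m-1)^2\,((e+3)m-1)}=\frac1{e+3}+O\Bigl(\frac1m\Bigr).
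\]

For $n=2$ and for $n\geqslant4$ we have $c(n,e)=c(n-1,e+1)$. These cases follow by induction on $n$ from Lemma~\ref{lem_trade}.
\end{proof}

\section{Maximal rank}\label{sec_proof}

In this section $X$, $n$, $E$ and $e$ are as in Theorem~\ref{thm_main}. We fix a very ample line bundle $H$ such that $E(H)$ is globally generated.

\subsection{Combinatorial part: tiling and the upper bound}

\begin{thm}\label{thm_upper}
Let $K$ be as in Proposition~\ref{prop_boxes}. Let $L$ be any line bundle, let $N=h^0(E(L))$, and let $m\geqslant1$. Then
\[
\rmax(E(L))\leqslant\Bigl(c(n,e)+\frac Km\Bigr)N+2\bigl(N-e\,h^0(L-KmH)\bigr).
\]
The same bound holds if only points of a given non-empty open subset of $X$ may be used.
\end{thm}

\begin{proof}
Pick a smooth point $p$ in the given open subset. Choose sections $s_0,\dots,s_n$ of $H$ such that $s_0(p)\neq0$ and the functions $x_i=s_i/s_0$ are local parameters at $p$. Choose $e$ global sections of $E(H)$ which form a basis of the fibre at $p$. On a small smooth affine neighbourhood $U$ of $p$, trivialise $H$ by $s_0$, trivialise $E(H)$ by the chosen sections, and trivialise $L$ arbitrarily. Then
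\[
V=H^0(X,E(L))\subset\cO(U)^e\qquad\text{and}\qquad V'=H^0(X,L-KmH)\subset\cO(U).
\]
By Lemmas~\ref{lem_basic}(i) and~\ref{lem_degeneration}, it is enough to bound $\rho(\Gamma)$ for $\Gamma=\Gamma(V)$.

Let $Q$ be the box of Proposition~\ref{prop_boxes}. For $a\in Q$ the monomial $x^a$ has degree at most $Km-1$, so it comes from a section of $(Km-1)H$. Hence $x^ag\,\epsilon_j\in V$ for all $g\in V'$ and $j\in[e]$. Viewing $\Gamma'=\Gamma(V')$ as a subset of $\NN^n$, we obtain
\[
(\Gamma'+Q)\times[e]\subset\Gamma .
\]

Let $q_1,\dots,q_n$ be the sides of $Q$. The lattice $q_1\ZZ\times\dots\times q_n\ZZ$ has index $|Q|$, so one of its cosets contains $T\geqslant|\Gamma'|/|Q|$ elements of $\Gamma'$. The translates of $Q$ by the elements of this coset tile $\ZZ^n$. Successive cuts parallel to the coordinate hyperplanes divide $\Gamma$ according to these tiles, and $T$ of the pieces are translates of $Q\times[e]$. We apply Lemma~\ref{lem_cut} to the cuts and Lemma~\ref{lem_basic}(ii) to the remaining pieces:
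\[
\rho(\Gamma)\leqslant T\,\rho(Q\times[e])+2\bigl(N-e\,|Q|\,T\bigr).
\]
Since $e\,|\Gamma'|\leqslant e\,|Q|\,T\leqslant N$ and $|\Gamma'|=h^0(L-KmH)$, the theorem follows from Proposition~\ref{prop_boxes}.
\end{proof}

\begin{rem}
For $L=dH$ and $m=\lceil\sqrt d\,\rceil$, the theorem gives
\[
\rmax(E(dH))\leqslant c(n,e)\,h^0(E(dH))+O(d^{\,n-1/2}).
\]
\end{rem}

\subsection{Algebraic part: apolarity and the lower bound}

For $n\geqslant3$ the lower bound is \eqref{eq_count}. On curves and surfaces we use functionals supported on a double divisor. For a hyperplane in $\PP^n$ and a line bundle, the argument below is that of \cite{CCG12}, \cite{DT15} and \cite{BuT16}. To carry it out on any variety we follow Buczy\'nska, Buczy\'nski and Farnik \cite{BBF24}: catalecticants are replaced by multiplication of sections for a splitting $L=A+B$, and the splitting is chosen in the lattice $N^1(X)$.

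Let $C\subset X$ be an effective Cartier divisor which is reduced and irreducible. For a vector bundle $\cF$ put
\[
u(\cF)=h^0(\cF)-h^0(\cF(-C)).
\]
This is the dimension of the image of $H^0(X,\cF)$ in $H^0(C,\cF|_C)$. By the Krull intersection theorem, $h^0(\cF(-tC))=0$ for large $t$.

\begin{thm}\label{thm_lower}
Let $L=A+B$ be any splitting into line bundles. For $t\in\ZZ$ put $u_t=u(A+tC)$ and $u'_t=u\bigl(E(B-(t+1)C)\bigr)$. Then
\[
\rmax(E(L))\geqslant\sum_{t\in\ZZ}\min(u_t,u'_t).
\]
\end{thm}

\begin{proof}
Only finitely many terms of the sum are non-zero. Let $s$ be the section of $\cO_X(C)$ defining $C$. A functional $\psi$ on $H^0(C,E(L-C)|_C)$ induces, by restriction, a functional $G$ on $H^0(X,E(L-C))$ which vanishes on the multiples of $s$. Consider the maps
\[
\kappa_t\colon H^0(X,A+tC)\to H^0\bigl(X,E(B-(t+1)C)\bigr)^*,\qquad \kappa_t(f)(g)=G(fg).
\]

We claim that $\rk\kappa_t\geqslant\min(u_t,u'_t)$ for all $t$ when $\psi$ is general. By semicontinuity, it suffices to find a suitable $\psi$ for each $t$ separately. Let $\nu=\min(u_t,u_t')$. Take $\nu$ general points of $C$, and at each of them general functionals on the fibres of $A+tC$ and of $E(B-(t+1)C)$. As $C$ is reduced and irreducible, the resulting evaluation maps from the two spaces of sections to $\kk^\nu$ are both surjective. Let $\psi$ be the sum, over the $\nu$ points, of the products of the two functionals. Then $G(fg)$ is the standard scalar product of the images of $f$ and $g$ in $\kk^\nu$, so $\rk\kappa_t=\nu$. This proves the claim.

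Fix a general $\psi$. Multiplication by $s$ is injective, so there is $F\in H^0(X,E(L))^*$ with $F(sg)=G(g)$ for all $g$. Suppose that $F$ is written as in Definition~\ref{def_rank}, and let $Z$ be the set of those $p_i$ which are not on $C$. Then $G$ kills every section that vanishes on $Z$.

At the points of $Z$, trivialise $A$ arbitrarily and trivialise $\cO_X(C)$ by $s$. Let $W_t\subset\kk^Z$ be the image of $H^0(X,A+tC)$ under evaluation. The multiples of $s$ in this space have image $W_{t-1}$, so $W_{t-1}\subset W_t$. The map $\kappa_t$ kills both the sections vanishing on $Z$ and the multiples of $s$. It therefore factors through $W_t/W_{t-1}$, and
\[
r\geqslant|Z|\geqslant\sum_t\dim W_t/W_{t-1}\geqslant\sum_t\rk\kappa_t\geqslant\sum_t\min(u_t,u'_t).\qedhere
\]
\end{proof}

\begin{example}
Let $X=\PP^2$, let $C$ be a line, and take $E=\cO^{\oplus e}$, $A=\cO$ and $L=\cO(d)$. The bound is
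\[
\sum_{t=0}^{d-1}\min\bigl(t+1,\ e(d-t)\bigr)=\frac{e}{e+1}\cdot\frac{d^2}{2}+O(d).
\]
In characteristic zero it applies to the forms $xG_1(y,z),\dots,xG_e(y,z)$, where the $G_j$ are general binary forms of degree $d-1$.
\end{example}

\begin{prop}\label{prop_lower}
Let $n\leqslant 2$ and $\varepsilon>0$. For sufficiently ample $L$,
\[
\rmax(E(L))\geqslant(c(n,e)-\varepsilon)\,h^0(E(L)).
\]
\end{prop}

\begin{proof}
Suppose that $n=1$. Let $C$ be a smooth point, and take $A=\cO_X$ and $B=L$. By Theorem~\ref{thm_fujita} there is a constant $t_0$, independent of $L$, such that $u_t=1$ and $u'_t=e$ for $t_0\leqslant t\leqslant\deg L-t_0$. So $\rmax(E(L))\geqslant\deg L-2t_0$, while $h^0(E(L))=e\deg L+\chi(E)$. This is the claim.

Suppose that $n=2$. By Bertini's theorem \cite[Thm~6.3]{Jou83}, we can take a reduced and irreducible $C\in|H|$. Multiplication by a section of $H$ which does not vanish identically on $C$ shows that $u_t$ is non-decreasing in $t$ and $u'_t$ is non-increasing.

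Fix a finite set of line bundles representing all classes of $N^1(X)/(e+1)N^1(X)$. Given $L$, choose $R$ in this set and a line bundle $B$ such that $L\equiv(e+1)B+R$. Put $A=L-B$. Then
\[
A\equiv\frac{eL+R}{e+1},\qquad B\equiv\frac{L-R}{e+1},\qquad A-eB\equiv R .
\]
Thus Lemma~\ref{lem_sections} applies to any fixed twist of $A$ or of $E(B)$. In particular, for fixed $t$ and sufficiently ample $L$, the numbers $u_t$ and $u_t'$ are the Euler characteristics of the corresponding bundles restricted to $C$. Riemann--Roch on $C$ then gives
\[
u_t-u'_t=(e+1)\,t\,H^2+\delta_R,\qquad\text{where }\ \delta_R=R\cdot H+eH^2+\chi(\cO_C)-\chi(E|_C).
\]

Fix an integer $t_0\geqslant1$ which is at least $|\delta_R|$ for all $R$ in our finite set. For sufficiently ample $L$ we have $u_{-t_0}\leqslant u'_{-t_0}$ and $u_{t_0}\geqslant u'_{t_0}$. By monotonicity and Theorem~\ref{thm_lower},
\[
\rmax(E(L))\geqslant\sum_{t\leqslant-t_0}u_t+\sum_{t\geqslant t_0}u'_t=h^0(A-t_0H)+h^0\bigl(E(B-(t_0+1)H)\bigr).
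\]
By Lemma~\ref{lem_sections}, up to an arbitrarily small multiple of $L^2$ the right hand side equals
\[
\frac{e^2+e}{(e+1)^2}\cdot\frac{L^2}{2}=\frac{1}{e+1}\cdot\frac{e\,L^2}{2},
\]
and $h^0(E(L))$ equals $e\,L^2/2$ with the same precision.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The lower bound is Proposition~\ref{prop_lower} for $n\leqslant2$ and \eqref{eq_count} for $n\geqslant3$. For the upper bound, fix $m$ with $K/m\leqslant\varepsilon/2$. By Lemma~\ref{lem_sections}, both $N=h^0(E(L))$ and $e\,h^0(L-KmH)$ equal $e\,L^n/n!$ up to an arbitrarily small multiple of $L^n$. So their difference is at most $\varepsilon N/4$ for sufficiently ample $L$, and Theorem~\ref{thm_upper} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_ratio}]
By Theorem~\ref{thm_main} and \eqref{eq_count}, it is enough to show that for every $\varepsilon>0$ and sufficiently ample $L$
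\begin{equation}\label{eq_generic}
\rgen(E(L))\leqslant\Bigl(\frac1{n+e}+\varepsilon\Bigr)h^0(E(L)).
\end{equation}
Let $\rho_0(V)$ be the least length of a regular tuple, not necessarily a relation. The map $\Phi_{\rho_0(V)}$ is dominant. Lemmas~\ref{lem_basic}(ii), \ref{lem_cut}, \ref{lem_degeneration}, \ref{lem_staircase} and~\ref{lem_trade} hold for $\rho_0$ with the same proofs. Indeed, there is now no equation to solve, so the constant lift to $\kk[[t]]$ replaces Lemma~\ref{lem_ift}.

In dimension zero a single point is regular, so $\rho_0(\ZZ^0\times[e+n])=1$. Applying Lemma~\ref{lem_trade} $n$ times, we find for $Q=I_{e+n}\times\dots\times I_{e+1}$ that
\[
\rho_0(Q\times[e])\leqslant e(e+1)\cdots(e+n-1)=\frac{e\,|Q|}{n+e}.
\]
The proof of Theorem~\ref{thm_upper}, run with this box, gives $\rgen(E(L))\leqslant N/(n+e)+2(N-e\,h^0(L-qH))$, where $q$ is the sum of the sides of $Q$. Now \eqref{eq_generic} follows from Lemma~\ref{lem_sections}.
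\end{proof}

\section{Further questions}\label{sec_questions}

\subsection{Lower order terms}
Theorem~\ref{thm_main} determines only the leading term of the maximal rank. On a surface, the next term in the bound of Theorem~\ref{thm_lower} depends on the curve $C$. Is the true second term governed by the curves of least degree on $X$?

\subsection{Other fibrations}
For scrolls, the dimension of the base decides whether a parameter is lost, however large the fibres are. What is the limit for a fibration with non-linear fibres, when the polarisation is made more positive only along the base?

\subsection{Number fields}
The relations of Section~\ref{sec_relations} are found over $\kk((t))$, and \eqref{eq_special} fails over $\QQ$. We do not know whether Corollary~\ref{cor_forms} holds for decompositions with rational coefficients.

\appendix
\section{Appendix: real, $p$-adic and other large fields}\label{app}

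A field $\kk$ is called \emph{large} if it satisfies \eqref{eq_special}. Equivalently, every integral $\kk$-scheme of finite type with a smooth $\kk$-point has a dense set of $\kk$-points, see \cite[Prop.~1.1]{Pop96}. Large fields are infinite. They include $\mathbb{R}$, $\QQ_p$ and $\mathbb{F}_q((t))$. Over such a field we define rank as in Definition~\ref{def_rank}, with $F$, $p_i$ and $\varphi_i$ all defined over $\kk$.

\begin{thm}\label{thm_large}
Theorem~\ref{thm_main} holds over any large field $\kk$, for every geometrically integral projective $X$ with a smooth $\kk$-point.
\end{thm}

In particular, for a real variety of dimension at least three with a smooth real point, all typical real ranks are asymptotic to the complex generic rank.

\begin{proof}
Lemma~\ref{lem_sections} follows from the case of the algebraic closure $\overline\kk$, since dimensions of cohomology groups do not change under field extension.

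Rank can only decrease on passing to $\overline\kk$. So for the lower bound it is enough to choose the functional of high rank over $\kk$. For $n\geqslant3$ this is possible because $\kk$-points are dense in an affine space. For $n\leqslant2$, take $H$ defined over $\kk$, and let $C$ be a smooth $\kk$-point or a general member of $|H|$ over $\kk$. Choose the splitting $L=A+B$ in the subgroup of $N^1(X_{\overline\kk})$ formed by classes of line bundles on $X$, which is also finitely generated. Then the general functional $\psi$ in the proof of Theorem~\ref{thm_lower}, and hence $F$, can be taken over $\kk$.

Except for Proposition~\ref{prop_three}, the proof of the upper bound uses only \eqref{eq_special}, the density of $\kk$-points in $X$, and the fact that $\kk$ is infinite. That proposition uses roots of unity, which we avoid as follows.

Let $\mathcal T$ be the space of all data $(\pi,\alpha_i,\beta_i,\tau_i)$, where $\pi$ is any monic polynomial of degree $m$, the polynomials $\pi-\alpha_i$ and $\pi-\beta_i$ have simple non-zero roots, and the $\tau_i$ are distinct and non-zero. It is an open subset of an affine space. Let $\mathcal T'\to\mathcal T$ be the finite \'etale cover which orders the roots of each $\pi-\alpha_i$ and each $\pi-\beta_i$.

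Every point of $\mathcal T'$ gives a tuple of $4m^3$ weighted points, by the formula in the proof of Proposition~\ref{prop_three}. This tuple is a relation, since that part of the proof applies to every monic $\pi$. It is regular over an open subset of $\mathcal T$. This subset is non-empty by the case $\pi=x^m$ over $\overline\kk$.

Finally, $\mathcal T'$ is smooth and has a $\kk$-point: take $\pi$ with $m$ distinct non-zero roots in $\kk$, and all $\alpha_i=\beta_i=0$. The connected component of this point maps onto $\mathcal T$, and its $\kk$-points are dense because $\kk$ is large. One of them gives the required regular relation over $\kk$.
\end{proof}

\end{document}
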